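\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tour}{\operatorname{tour}}
\newcommand{\pf}{\noindent{\em Proof:\/}\ }
\newcommand{\epf}{$\Box$\medskip}

\begin{document}

\title{On the Minimum Tour of a Random Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tour of an $n\times n$ matrix $X$ is an assignment whose permutation is a single cycle. Finding the tour of least sum is the asymmetric traveling salesman problem. For matrices with independent uniform or exponential entries, it has been asked since the 1970s whether the minimum assignment leads to the minimum tour in polynomial time. The best previous bound known to us is quasi-polynomial, and the difference of the two minima was known only to within a factor of $\log^2 n$. In this paper we settle both matters.

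\textbf{Theorem} There is an algorithm that finds the minimum tour of every matrix and, on such a random matrix, runs in polynomial time with probability tending to 1. Moreover, $n$ times the difference between the minimum tour and the minimum assignment converges in law to the sum of the points of a Poisson process whose expected number of points above $t>0$ is
$$-\log\left(1-\frac{t}{e^t-1}\right).$$
\end{abstract}

\section{Problem Description and Background}

Suppose that $X=(x_{ij})$ is a nonnegative $n\times n$ matrix. An {\em assignment\/} is a bijection $M$ from rows to columns, which we also regard as a set of $n$ entries. Its value $\val(M)$ is the sum of these entries. It is a {\em tour\/} if, as a permutation of $[n]=\{1,\dots,n\}$, it is a single cycle. We write $\min(X)$ and $\tour(X)$ for the least values of an assignment and of a tour. Until Section~\ref{sec:other} the entries are independent and exponential with rate 1. An event holds {\em with high probability\/} if its probability tends to 1 as $n\to\infty$.

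The minimum assignment is by now well understood. Aldous \cite{al} proved that it tends to $\zeta(2)$. The formulas for its mean conjectured by Parisi, by Coppersmith and Sorkin \cite{cs}, and by Buck, Chan and Robbins \cite{bcr} were proved in \cite{lw1,lw2,nps}. Recently W\"astlund \cite{wa} showed how to compute its distribution, and Mordant \cite{mo} proved a central limit theorem for uniform entries.

An early reason for studying $\min(X)$ was that it is an easily computed lower bound for $\tour(X)$, whose computation is NP-hard. Bellmore and Malone \cite{bm} argued in 1971 that branching on the cycles of the minimum assignment should find the minimum tour of a random matrix in polynomial time. Lenstra and Rinnooy Kan \cite{lr} pointed out that the argument rests on unjustified probabilistic assumptions. For uniform entries Karp \cite{k1} proved that $\tour(X)/\min(X)$ tends to 1, and Dyer and Frieze \cite{df} improved the estimate. Frieze and Sorkin \cite{fs} showed that $\tour(X)-\min(X)$ is $O(n^{-1}\log^2 n)$ with high probability and has mean at least $c/n$. They also gave an exact algorithm that takes time $\exp(n^{1/2+o(1)})$ with high probability. A preprint of Bell and Frieze \cite{bf} lowers this to $\exp(\log^{2+o(1)}n)$.

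Our main result is the following.

\begin{theorem}\label{th:alg}
There are a constant $C$ and a deterministic algorithm that finds a minimum tour of every matrix, such that on the random matrix $X$ the algorithm uses at most $n^C$ arithmetic operations and comparisons with high probability.
\end{theorem}

The proof also determines the difference of the two minima. Put
$$G(t)=\frac{t}{e^t-1}.$$

\begin{theorem}\label{th:gap}
The random variable $n(\tour(X)-\min(X))$ converges in law to the sum $W$ of the points of a Poisson process on $(0,\infty)$ whose expected number of points above $t$ is
$$\sum_{\ell\ge1}\frac{G(t)^\ell}{\ell}=-\log(1-G(t)).$$
\end{theorem}

\begin{example}
The term with index $\ell$ is the price of removing the cycles of length $\ell$ from the minimum assignment. The terms $\ell=1$ and $\ell=2$ contribute $\zeta(2)$ and $\zeta(2)-\zeta(3)$ to
$$E(W)=-\int_0^\infty\log(1-G(t))\,dt\approx2.84.$$
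\end{example}

Both theorems also hold for entries uniform on $[0,1]$. We count the diagonal as part of the input. It plays no part in a tour, so if it is not supplied one may draw it at random.

Here is the idea. Only polynomially many assignments lie within a constant times $(\log n/n)^{3/2}$ of the minimum. If the constant is large, they are varied enough to join all long cycles into one. Short cycles cost far more than this to remove, so we first branch on them. We must show that the branching is polynomial and that it distorts the law of the matrix by only a polynomial factor. The exponent $3/2$ agrees with the cubic law for near-minimum matchings predicted by Aldous and Percus \cite{ap}.

Section~\ref{sec:theory} describes the assignments that are close to the minimum.

In Section~\ref{sec:perm} we prove what we need about random permutations.

Section~\ref{sec:alg} gives the algorithm and proves both theorems.

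We treat other distributions in Section~\ref{sec:other}.

Throughout, $n$ is large, $\lambda=\log n$ and $\kappa=(\log\lambda)^2$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. The {\em distance\/} between two assignments or permutations is the number of points at which they differ.

\section{Theory for assignments near the minimum}\label{sec:theory}

With probability 1 all assignments have different values. Let $M_0$ be the minimum assignment. The {\em penalty\/} $\delta_i(X)$ of row $i$ is the increase in the minimum when the entry of $M_0$ in that row is forbidden.

Until Section~\ref{sec:delete} we reorder the columns so that $M_0$ is the diagonal. We regard the rows as vertices and the position $(i,j)$ as an arc from $i$ to $j$. Any other assignment is then described by a set of disjoint directed cycles.

\subsection{The law of the reduced matrix}

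Fix a vertex $r$, and give the arc $(i,j)$ the length $x_{ij}-x_{ii}$. No cycle has negative length. Let $w_i$ be the length of the shortest path from $i$ to $r$, and let $f(i)$ be the next vertex on that path, with $w_r=0$ and $f(r)=r$. Thus $f$ is a {\em tree with root $r$}, by which we mean a function whose only cycle is the fixed point $r$. Put
$$u_i=x_{ii}+w_i,\qquad \bar x_{ij}=x_{ij}-u_i+w_j.$$
We call $\bar x_{ij}$ the {\em cost\/} of the arc. It is nonnegative, it vanishes for $j\in\{i,f(i)\}$, and
$$\val(\tau)=\min(X)+\sum_i\bar x_{i\tau(i)}.$$
In particular $\delta_i$ is the least cost of a cycle through $i$ other than the loop.

The $2n$ numbers $u_i,w_j$ leave $2n-1$ gaps on the line. Let $a_t$ be the number of $u$'s above the $t$th gap, and $b_t$ the number of $w$'s below it.

We compare these objects with the {\em free model}. In it $y_1,\dots,y_n$ are independent and uniform on $(0,1)$. Given these, independently for each $i$, we choose $z_i$ uniformly in $(y_i,1)$ and then $f(i)$ uniformly in $N_i=\{j:y_j<z_i\}$. The model also includes an independent array $E_{ij}$ of independent exponentials of rate 1.

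\begin{theorem}\label{th:free}
In the free model, $f$ is a tree with root $r$ with probability $n^{-2}$. Conditionally on this, $f$ and the order of the numbers $z_i,y_j$ have the same joint law as $f$ and the order of the numbers $u_i,w_j$ obtained from $X$. Given $f$ and this order, the gaps between the $u_i,w_j$ are independent exponentials of rates $a_tb_t$, and
$$\bar x_{ij}=(w_j-u_i)_++E_{ij}\qquad\text{for }j\notin\{i,f(i)\},$$
where the $E_{ij}$ are further independent exponentials of rate 1.
\end{theorem}
\pf
The reordered matrix has density $n!\exp(-\sum x_{ij})$ on the cone where the diagonal is minimum. Divide this cone according to $f$. The $2n-1$ entries $x_{ij}=u_i-w_j$ with $j\in\{i,f(i)\}$ form a spanning tree on the rows and columns, so passing from them to $(u,w)$ has Jacobian 1. The part of the cone belonging to $f$ is described by requiring that these entries be nonnegative and that every other entry be $(u_i-w_j)_++E_{ij}$ with $E_{ij}\ge0$. If $g_t$ is the $t$th gap, then
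$$\sum_{i,j}x_{ij}=\sum_ta_tb_tg_t+\sum_{j\notin\{i,f(i)\}}E_{ij}.$$
This proves the last assertion. It also shows that a tree $f$, together with an order in which each $u_i$ exceeds $w_i$ and $w_{f(i)}$, has probability $n!/\prod_ta_tb_t$.

In the free model $-\log(1-y_i)$ and $-\log(1-z_i)$ are the first two points of a Poisson process of rate 1. As we move up the line, the next point therefore belongs to a uniformly chosen index whose $z_i$ has not yet been passed. So the same order has probability $1/(n\prod_ta_t)$, and then $f$ has probability $1/\prod_i|N_i|$. By sorting the gaps according to the point just above them we find that $\prod_tb_t=(n-1)!\prod_i|N_i|$. The ratio of the two probabilities is therefore always $n^2$.
\epf

Conditioning on an optimal basis goes back to Karp \cite{k2} and to Dyer, Frieze and McDiarmid \cite{dfm}. The pieces in the proof form an explicit simplicial decomposition of the cone studied in \cite[Section 2.1]{bcr}, with the generators found there.

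From now on we estimate probabilities and nonnegative expectations in the free model and multiply by $n^2$. About the costs we use that $\bar x_{ij}\le E_{ij}$ for $j\in N_i$, and that $\bar x_{ij}\ge E_{ij}$ for $j\notin\{i,f(i)\}$.

We record two consequences. We have $\min(X)=\sum_t(a_t+b_t-n)g_t$ and $n(a_t+b_t-n)\le a_tb_t$. So $n\min(X)$ is at most a sum of $2n-1$ independent exponentials of rate 1, and
\begin{equation}\label{eq:three}
E(\min(X))\le2,\qquad \Pr(\min(X)>3)\le e^{-cn}.
\end{equation}
Also $b_t\ge t/2$ and $a_t\ge n-t/2$, so adding the gaps gives
\begin{equation}\label{eq:range}
E\Big(\max_{i,j}(u_i-w_j)\Big)\le C\lambda/n.
\end{equation}

\subsection{The birthday lemma}

\begin{lemma}\label{lem:birth}
Suppose that we make $m\le n$ draws, the $t$th being uniform in $[d_t]$, where $d_t\le n$ may depend on the earlier draws. The probability that at most $m^2/(100n)$ draws repeat an earlier value is at most $Cn\exp(-cm^2/n)$.
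\end{lemma}
\pf
We may assume that $m\ge\sqrt n$. Write the $t$th draw as $\lceil U_td_t\rceil$, with $U_t$ independent and uniform on $(0,1)$. By Chernoff's bound, except with probability $n\exp(-cm^2/n)$, for every integer $d$ with $m/4\le d\le n$ at least $md/(6n)$ of the first $\lfloor m/2\rfloor$ variables $U_t$ are at most $d/n$. If the repeats are as few as stated, the first $\lfloor m/2\rfloor$ draws then occupy at least $md/(8n)$ points of each such $[d]$. Moreover at least $m/5$ of the later draws must have $d_t\ge m/4$. Each such draw is a repeat with conditional probability at least $m/(8n)$. Since $m^2/(40n)$ is more than twice the permitted number of repeats, a second use of Chernoff's bound finishes the proof.
\epf

\begin{proposition}\label{pro:count}
{\rm(a)} Except with probability $\exp(-c\lambda^{2.2})$, for every entry the least assignment containing it is within distance $\sqrt n\lambda^{1.1}$ of $M_0$.

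{\rm(b)} For $A\ge0$, the expected number of assignments of value at most $\min(X)+A(\lambda/n)^{3/2}$ is at most $n^{A+C}$.
\end{proposition}
\pf
Condition on $y,z$ in the free model and number the vertices in increasing order of $y$. Then $N_i=[d_i]$ with $d_i\ge i$.

The least assignment containing $(r,j)$ is given by this arc followed by the $f$-path from $j$ to the root $r$. Following $f$ until a vertex repeats is a sequence of draws as in Lemma~\ref{lem:birth}. Summing over $r$ and $j$ gives (a).

For (b), let $P_{ij}=1/d_i$ for $j\le d_i$ and $P_{ij}=0$ otherwise. We claim that
\begin{equation}\label{eq:Am}
\sum_{\tau\text{ moves }m\text{ points}}\ \prod_{\tau(i)\ne i}P_{i\tau(i)}\le Cn^3e^{-cm^2/n}.
\end{equation}
Fix the set $J$ of least points of the nontrivial cycles of $\tau$. From each $k\in J$ run the Markov chain $P$ until it first steps into $[k]$. Every state $i\ge k$ has $d_i\ge k$, so the final position is uniform in $[k]$ and independent of the preceding path. Hence the terms belonging to $J$ sum to at most $\prod_{k\in J}k^{-1}$ times the probability that these walks make $m$ draws in all, with at most $|J|$ repeats. If $|J|\le m^2/(100n)$ we apply Lemma~\ref{lem:birth}. Otherwise we bound the probability by $2^{|J|-m^2/(100n)}$. Since $\sum_J\prod_{k\in J}(2/k)=\binom{n+2}{2}$, we obtain (\ref{eq:Am}).

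Put $\beta=n^{3/2}/\sqrt\lambda$. Give an arc the cost 0 if it follows $f$, and $E_{ij}$ otherwise; these are lower bounds for the true costs. The mean of $\exp(-\beta\cdot\text{cost of }\tau)$ is then at most $\prod_{\tau(i)\ne i}(P_{i\tau(i)}+1/\beta)$. Row $i$ of the matrix $(P_{ij}+1/\beta)$ is $1+n/\beta$ times a mixture of the uniform laws on $[d_i]$ and on $[n]$. Since (\ref{eq:Am}) holds for every choice of the $d_i\ge i$, we get
$$E\sum_\tau e^{-\beta(\val(\tau)-\min(X))}\le Cn^5\sum_m e^{mn/\beta-cm^2/n}\le n^C.$$
Each assignment counted in (b) contributes at least $n^{-A}$ to the sum.
\epf

\subsection{The funnel lemma}

We now want to construct cheap cycles. In the free model let $H=\{j:y_j<1/2\}$, and call $i$ {\em wide\/} if $z_i>1/2$. If $i$ is wide then $H\subseteq N_i$.

An {\em $m$-funnel\/} has the following parts, where $c_2$ is a constant fixed in the next lemma.
\begin{itemize}
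\item The {\em stem\/} is an $f$-path of $4m$ distinct vertices, divided into four quarters. The second quarter is the {\em neck}.
\item The {\em exits\/} are at least $m/8$ wide vertices of the third quarter.
\item The {\em entrances\/} are at least $c_2m^2$ vertices of $H$ whose $f$-paths first meet the stem in its first quarter, after at most $m$ steps.
\end{itemize}
The vertices of the funnel are those of the stem and of these paths. An $f$-path from an entrance to an exit contains the neck and has at most $4m$ vertices. We require the lengths of all such paths to have the same parity, which we call the parity of the funnel.

\begin{lemma}\label{lem:funnel}
There are positive constants $m_0,c_1,c_2$ with the following property. Suppose that $m_0\le m\le\sqrt{n/\lambda}$ and that $S$ is a fixed set of at most $2\sqrt n$ vertices. Except with probability $Ce^{-cn/m^2}+Ce^{-c\sqrt n}$, the free model has $K_m=\lceil c_1n/m^2\rceil$ disjoint $m$-funnels that avoid $S$.
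\end{lemma}
\pf
Except with probability $Ce^{-c\sqrt n}$, for every $z\in[n^{-1/2},1]$ the number of $y_j<z$ lies between $0.9nz$ and $1.1nz$. Condition on such $y$.

Let $q=\lfloor c_0n/m^2\rfloor$ with $c_0$ small, and choose $2q$ independent uniform starting points in $H$. Initially the vertices of $S$ are marked. From each starting point in turn we make a {\em run}. At an unmarked vertex $i$ the run marks $i$, reveals $z_i$ and $f(i)$, and moves to $f(i)$. At a marked vertex it is {\em interrupted\/} and stops. Each of the first $q$ runs marks at most $4m$ vertices, and each of the others at most $m$. So at most $s=5qm+2\sqrt n$ vertices are ever marked.

We first show that each run, given the earlier ones, is interrupted with probability at most $1/4$. Put $\xi_i=1/\max(z_i,n^{-1/2})$ and $\bar y_j=\max(y_j,n^{-1/2})$. The step from $i$ is interrupted with probability at most $2s\xi_i/n$. A newly marked vertex $j$ has $E(\xi_j)\le2+2\log(1/\bar y_j)$. If $j$ is uniform in $N_i$, then $\Pr(\bar y_j<e^{-t}/\xi_i)\le\frac{11}{9}e^{-t}$. Hence, given $\xi_i$, the mean of the next $\xi$ (taken as 0 if the run stops) is at most
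$$5+2\log\xi_i\le6+\xi_i/2.$$
The start of a run acts as a step from a vertex with $\xi=2$. So the mean of $\xi$ is at most 12 at every step. The probability of an interruption is thus at most $Cms/n$, which is below $1/4$ if $c_0$ is small.

Every step lands in $H$ with conditional probability at least $0.45$, and every newly marked vertex is wide with conditional probability at least $1/2$. Call one of the first $q$ runs a stem if it marks $4m$ vertices, with at least $m/4$ vertices of $H$ in its first quarter and at least $m/4$ wide vertices in its third. For large $m_0$ each run is a stem with conditional probability at least $1/2$. So there are at least $q/4$ stems, except with probability $e^{-cq}$.

Let $B$ be the marked set at this stage. The {\em basin\/} of a stem is the set of $j\in H$ whose $f$-path first meets $B$ in the first quarter of that stem, after at most $m$ steps. Consider the last $q$ runs. Until they have hit the first quarters of $q/8$ stems, the first quarters of the other stems contain at least $qm/32$ vertices of $H$. Each newly marked vertex steps to one of these with probability at least $qm/(64n)$, and a run marks at least $3m/4$ vertices on average. So each run hits a new stem in its first quarter with probability at least $c_0/200$. Hence, for a constant $c_3>0$ and except with probability $e^{-cq}$, at least $c_3q$ different basins contain one of the last $q$ starting points.

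These starting points are independent of the basins. The basins with fewer than $2c_2m^2$ points have total size at most $2c_2c_0n$. If $c_2$ is small they receive fewer than $c_3q/2$ starting points, except with probability $e^{-cq}$. So at least $c_3q/2$ stems have basins of size at least $2c_2m^2$. We obtain the parity condition by discarding at most half of each basin and half of the wide vertices. The resulting funnels are disjoint and avoid $S$, because the path from a vertex has only one first meeting with $B$.
\epf

Fix such families as functions of $y,z,f$. A {\em link\/} from one funnel to another is an arc $(i,j)$ from an exit of the first to an entrance of the second. Its cost is at most $E_{ij}$. A cycle of links among disjoint funnels, joined up by $f$-paths, gives a cycle of vertices of the same cost.

\begin{lemma}\label{lem:link}
Suppose that $m/2\le m'\le2m$. There is a constant $C_1$ such that, given the families and except with probability $e^{-n/m^2}$, the following hold for the links of cost at most $C_1/(nm)$.

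{\rm(a)} Any $K_m/100$ of the $m$-funnels send such a link to any $K_{m'}/100$ of the $m'$-funnels.

{\rm(b)} Every set $I$ of at least $K_m/5$ of the $m$-funnels contains a cycle of such links that misses at most $K_m/20$ members of $I$.
\end{lemma}
\pf
In (a) there are at least $cn/m$ exits and $cn$ entrances. The probability that all the corresponding $E_{ij}$ exceed $C_1/(nm)$ is at most $\exp(-cC_1n/m^2)$. There are at most $\exp(Cn/m^2)$ pairs of sets, so (a) holds for large $C_1$.

We deduce (b) from the case $m'=m$ by the argument of \cite{bks}. Run depth-first search on $I$, and stop when the finished and the unvisited funnels are equal in number. There is no link from the former to the latter, so each set has fewer than $K_m/100$ members. The other funnels form a path. Close it by a link from its last $\lceil K_m/100\rceil$ members to its first $\lceil K_m/100\rceil$.
\epf

\subsection{Two consequences of the funnel lemma}

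\begin{proposition}\label{pro:cheap}
Except with probability $\exp(-c\lambda^{2.2})$, for every $s$ with $\sqrt n\lambda^4\le s\le cn$ at least $s$ rows have penalty at most $Cs/n^2$.
\end{proposition}
\pf
Apply Lemmas~\ref{lem:funnel} and~\ref{lem:link} to all powers $m$ of 2 between $m_0$ and $\sqrt n/\lambda^{1.1}$. For the largest $m$ we get a cycle through at least half of the funnels, of cost at most $t_0=C\lambda^{3.3}n^{-3/2}$. Fix a vertex $o$ on it. Call a funnel $t$-near if there are walks of cost at most $t$ from $o$ to the start of its neck and from the end of its neck to $o$.

If half of the $2m$-funnels are $t$-near, then by Lemma~\ref{lem:link}(a) all but a fraction $2/100$ of the $m$-funnels are $(t+C_1/(nm))$-near. We sum a geometric series. For each $m\le\sqrt n/\lambda^4$ in our range, $t_0\le1/(nm)$, and so half of the $m$-funnels are $C/(nm)$-near. Their necks contain at least $cn/m$ vertices other than $o$. Each of these lies on a closed walk through $o$, and hence on a cycle, of cost at most $C/(nm)$. Now take $m$ to be a small constant times $n/s$.
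\epf

A {\em kit\/} consists of permutations $\tau_1,\dots,\tau_n$ and, for each $p$, a set of cycles called the {\em patches\/} of $\tau_p$, with the following properties.
\begin{itemize}
\item Each $\tau_p$ moves at most $\sqrt n\lambda^{0.6}$ points, and any two are at distance at least $\sqrt{n\lambda}$.
\item Each $\tau_p$ has at most $\lambda^3$ patches. Their supports are disjoint from one another and from that of $\tau_p$. Each has even length at most $\sqrt n/\lambda$, and their total length is at least $\sqrt n\lambda^{1.25}$.
\end{itemize}
A {\em product\/} of the kit is some $\tau_p$ multiplied by at most $\kappa+1$ distinct patches of $\tau_p$.

\begin{proposition}\label{pro:kit}
For every $A$ there is an $A'$ with the following property. Suppose that $S$ is a fixed set of at most $2\sqrt n$ rows. Except with probability $n^{-A}$, there is a kit that fixes $S$ pointwise and all of whose products $\tau$ satisfy
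$$\val(M_0\tau)\le\min(X)+A'(\lambda/n)^{3/2}.$$
\end{proposition}
\pf
Take $m=\lfloor\sqrt{n/(B\lambda)}\rfloor$, with the constant $B$ large in terms of $A$. Then $K_m\ge c_1B\lambda$. By choosing at random we can find $n$ sets $I_p$ of $m$-funnels with $|I_p\setminus I_{p'}|\ge K_m/5$ whenever $p\ne p'$. Let $\tau_p$ be the cycle that Lemma~\ref{lem:link}(b) finds in $I_p$. It has $O(\sqrt{n\lambda})$ vertices and cost $O((\lambda/n)^{3/2})$, with constants depending on $B$. Two of these cycles differ on at least $K_m/10$ necks, and so at more than $\sqrt{n\lambda}$ points.

For the patches take $m'=\lfloor\sqrt n/\lambda^{1.3}\rfloor$, and keep the $m'$-funnels of the more frequent parity. Their number $K$ is of order $\lambda^{2.6}$. The links with $E_{ij}\le\lambda^{1.4}n^{-3/2}$ contain a random digraph on these funnels with independent arcs of probability $\rho=c\lambda^{0.1}/K$. In a given set of $\lceil K/2\rceil$ funnels the expected number $\mu$ of directed 30-cycles is of order $\lambda^3$. Janson's inequality \cite[Theorem 2.18]{jlr} bounds the probability that there is none by $\exp(-\mu^2/\Delta)$, where $\Delta$ is the expected number of ordered pairs of such cycles, equal or not, that share an arc. Two distinct cycles intersect in a union of paths, and $K\rho\ge1$. Hence
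$$\Delta/\mu^2\le C/\mu+C/(K^2\rho)\le C\lambda^{-2.7}.$$
We sum over the at most $2^K$ sets. Except with probability $\exp(-c\lambda^{2.7})$, each contains a 30-cycle, and we can greedily choose $cK$ disjoint ones. They give disjoint cycles of vertices, each of even length between $m'$ and $120m'$ and of cost at most $30\lambda^{1.4}n^{-3/2}$.

It remains to discard the cycles that meet $\tau_p$. The cycle $\tau_p$ consists of at most $K_m$ paths of $f$. If one of them meets a patch inside an $m'$-funnel, then it either ends in that funnel or traverses the whole last quarter of its stem. So we discard at most $K_m+4mK_m/m'=O(\lambda^{1.8})$ cycles, and the rest have total length at least $c\sqrt n\lambda^{1.3}$. Costs add over disjoint cycles, and $\kappa\lambda^{1.4}=o(\lambda^{3/2})$.
\epf

\subsection{Deleting entries}\label{sec:delete}

For a set $F$ of positions, let $X^F$ be $X$ with these entries replaced by $+\infty$, and let $M_F$ be its minimum assignment. Fix $F$ with $|F|\le\lambda+1$, and let $\tilde X$ be $X$ with 4 added to each entry of $F$. The law of $\tilde X$ is that of $X$ conditioned on an event of probability $e^{-4|F|}\ge n^{-5}$. If either $X^F$ or $\tilde X$ has minimum at most 3, the two have the same assignments of value less than 4. Therefore Propositions~\ref{pro:count}(b) and~\ref{pro:kit} hold for $X^F$ on the event $\val(M_F)\le3$, with the loss of a factor $n^5$.

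There are only $\exp(O(\lambda^2))$ such sets $F$. So (\ref{eq:three}) and Propositions~\ref{pro:count}(a) and~\ref{pro:cheap}, applied to $\tilde X$, give the following.

\begin{lemma}\label{lem:all}
With high probability, all $F$ with $|F|\le\lambda$ have these properties.

{\rm(a)} $\val(M_F)\le3$.

{\rm(b)} For every entry $e$, the distance from $M_F$ to $M_{F\cup\{e\}}$ is at most $\sqrt n\lambda^{1.1}$.

{\rm(c)} The conclusion of Proposition~\ref{pro:cheap} holds for $X^F$. $\Box$
\end{lemma}

For a bounded number of deletions we can be more exact.

\begin{proposition}\label{pro:rows}
Fix $k$, and let $F$ consist of the entries of $M_0$ in the first $k$ rows. Then $n\delta_1,\dots,n\delta_k$ converge jointly in law to independent variables that exceed $t$ with probability $G(t)$, and
$$n\big(\val(M_F)-\min(X)-\delta_1-\dots-\delta_k\big)\to0$$
in probability.
\end{proposition}
\pf
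Consider one row $i$. Let $T_j$ be the least value of an assignment of the other rows to the columns other than $j$. Then $\delta_i$ is the difference of the two smallest numbers $x_{ij}+T_j$. Let $b(u)=|\{j:T_j<u\}|$ and $\Lambda(u)=\sum_j(u-T_j)_+$. Integrating over row $i$ gives
$$\Pr(n\delta_i>t\mid\text{other rows})=e^{t/n}\int b(u-t/n)e^{-\Lambda(u)}\,du.$$
Nair, Prabhakar and Sharma \cite{nps} proved that the successive gaps between the sorted $T_j$ are independent exponentials of rates $j(n-j)$, $1\le j<n$. Substitute $y=1-e^{-\Lambda(u)}$, so that the integral becomes $\int_0^1b(u-t/n)/b(u)\,dy$. By the law of large numbers, for fixed $y$,
$$\frac{b(u)}n\to y,\qquad\frac{b(u-t/n)}n\to\frac{ye^{-t}}{1-y+ye^{-t}}$$
in probability. The integrand is at most 1, so
\begin{equation}\label{eq:onerow}
\Pr(n\delta_i>t\mid\text{other rows})\to\int_0^1\frac{e^{-t}\,dy}{1-y+ye^{-t}}=G(t)
\end{equation}
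in probability.

Next, suppose that $X'$ is obtained from $X$ either by resampling one fixed row, or by deleting from each of several fixed rows the entry of a prescribed rank within that row. Let $i$ be an unchanged row. By Proposition~\ref{pro:count}(a) or Lemma~\ref{lem:all}(b), the two minimum assignments are at distance $o(n)$ with high probability. By symmetry they differ in row $i$ with probability $o(1)$.

Consider the event that they agree in row $i$ and $n\delta_i(X)>t>n\delta_i(X')$. Raising their common entry in row $i$ by $t/n$ makes them disagree there. This map is injective, since it preserves the minimum assignment of $X$, and it multiplies the density by $e^{-t/n}$. So the event has probability $o(1)$. The same holds with $X$ and $X'$ exchanged. Letting $t$ range over a finite grid, and using the tightness of $n\delta_i(X)$, we conclude that
\begin{equation}\label{eq:stable}
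n(\delta_i(X)-\delta_i(X'))\to0\quad\text{in probability.}
\end{equation}

By resampling row $k$ we approximate $n\delta_1,\dots,n\delta_{k-1}$ by variables that do not depend on that row. Together with (\ref{eq:onerow}), this proves the first assertion by induction. By (\ref{eq:three}), the entry of $M_0$ in a given row has mean at most $2/n$, so its rank in the row is tight. Hence (\ref{eq:stable}), and the agreement in row $i$, also hold when we delete the entries of $M_0$ in rows $1,\dots,i-1$. Summing over $i\le k$ proves the second assertion.
\epf

\section{Random permutations}\label{sec:perm}

\subsection{Anchored permutations}

Let $\alpha$ be a permutation of a set $N$, and let $V\subseteq N$. The {\em induced\/} permutation $\alpha_V$ sends $v\in V$ to the next point of $V$ on its cycle. If $\alpha$ is uniform, so is $\alpha_V$. Products are read from right to left. If $\sigma$ moves only points of $V$, then
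\begin{equation}\label{eq:induce}
(\sigma\alpha)_V=\sigma\alpha_V,\qquad(\alpha\sigma)_V=\alpha_V\sigma,
\end{equation}
and $\alpha$, $\sigma\alpha$, $\alpha\sigma$ have the same cycles missing $V$. Passing to induced permutations does not increase distance, because the paths from different points of $V$ are disjoint.

We say that $\alpha$ is {\em anchored\/} in $V$ if every cycle meets $V$. A random permutation is {\em $V$-uniform\/} if it is uniform among those anchored in $V$. Thus a uniform permutation is $N$-uniform.

\begin{lemma}\label{lem:anchor}
A fraction $|V|/|N|$ of all permutations are anchored in $V$. Suppose that $\alpha$ is $V$-uniform and $\emptyset\ne V'\subseteq V$. Let $S$ be the union of the cycles missing $V'$.

{\rm(a)} The expected number of these cycles is at most $\log(|V|/|V'|)$. The expected number that also miss a given set $Q$, disjoint from $V$, is at most $(|V|/|Q|)\log(|V|/|V'|)$.

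{\rm(b)} A given point lies in $S$ with probability at most $1/|V'|$, and two given points do so with probability at most $4/|V'|^2$.

{\rm(c)} Given these cycles, the rest of $\alpha$ is $V'$-uniform.
\end{lemma}
\pf
Each anchored permutation arises in exactly one way by choosing $\alpha_V$ and then inserting the other points in a fixed order, each directly after a point already present. This gives the count. It also shows that $\alpha_V$ is uniform and independent of the anchors, where the anchor of a point is the last point of $V$ at or before it.

The expected number of cycles of $\alpha_V$ missing $V'$ is the sum of $1/j$ over $|V'|<j\le|V|$. If we insert $Q$ first, we see that a given point of $V$ anchors no point of $Q$ with probability $(|V|-1)/(|V|+|Q|-1)$. This proves (a).

The cycles through $j$ given points of $V\setminus V'$ all miss $V'$ with probability $1/\binom{|V'|+j}{j}$, as one sees from the permutation induced on these points and $V'$. Two points share an anchor with probability at most $2/|V|$. This proves (b), and (c) is immediate.
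\epf

\begin{lemma}\label{lem:move}
Let $S$ and $V$ be disjoint subsets of $N$. Suppose that $\alpha$ is a random permutation such that the restriction of $\alpha^{-1}$ to $S$ is deterministic and $\alpha_{N\setminus S}$ is $V$-uniform. If $\theta$ is a fixed permutation moving $d$ points, then the law of $(\alpha\theta)_{N\setminus S}$ is within $d/|V|$ of $V$-uniform in total variation.
\end{lemma}
\pf
Fix one possible value $\gamma$ of $\alpha$. Then $\alpha=\sigma\gamma$, where $\sigma$ fixes $S$ pointwise. By (\ref{eq:induce}), $(\alpha\theta)_{N\setminus S}=\alpha_{N\setminus S}\theta'$, where
$$\theta'=(\gamma_{N\setminus S})^{-1}(\gamma\theta)_{N\setminus S}$$
is deterministic and moves at most $d$ points. Let $U$ consist of these points and $V$. Right multiplication by $\theta'$ preserves the set of permutations anchored in $U$. Those anchored in $V$ form a fraction $|V|/|U|$ of this set, and so do their images. The total variation distance is therefore at most $(|U|-|V|)/|V|$.
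\epf

\subsection{The closing lemma}

Let $V_0\supset V_1\supset V_2\supset V_3$ be the initial segments of $[n]$ whose sizes are the integer parts of
$$\sqrt n\lambda^7,\qquad\sqrt n\lambda^3,\qquad\sqrt n\lambda^{1.2},\qquad\sqrt n.$$

We will use a formula of Boccara \cite{bo}. If $\theta$ permutes $d$ points with cycle lengths $\ell_1,\ell_2,\dots$, and $\gamma$ is a uniform $d$-cycle, then $\gamma\theta$ is a $d$-cycle with probability
$$\int_0^1\prod_i\big((1-t)^{\ell_i}-(-t)^{\ell_i}\big)\,dt.$$
If $\theta$ has no fixed point, this is at most
\begin{equation}\label{eq:boc}
\int_0^1\big((1-t)^2+t^2\big)^{d/2}dt\le\int_0^1e^{-t(1-t)d}\,dt=\frac{2+o(1)}d.
\end{equation}

\begin{lemma}\label{lem:close}
Suppose that $V_2\subseteq N\subseteq[n]$, that $\pi$ is a $V_2$-uniform permutation of $N$, and that we are given a kit that moves only points of $N\setminus V_3$. With high probability, uniformly in $N$ and the kit, $\pi\tau$ is a single cycle on $N$ for some product $\tau$.
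\end{lemma}
\pf
Call $p$ {\em good\/} if $\tau_p$ has two products $\tau$, of opposite signs, for which $\pi\tau$ is anchored in $V_3$. We first show that each $p$ is good with high probability.

By Lemma~\ref{lem:move} we may suppose that $\alpha=\pi\tau_p$ is $V_2$-uniform. Let $S$ be the union of its cycles missing $V_3$. By Lemma~\ref{lem:anchor}, with high probability there are at most $\kappa$ of them, each meets a patch, and no two consecutive points of a patch both lie in $S$. Condition on such cycles. Choose a patch meeting each, and let $\theta$ be the product of the distinct chosen patches, with or without one further patch. The two versions have opposite signs.

A cycle of $\alpha\theta$ inside $S$ would contain a point $i$ moved by $\theta$, since every cycle of $\alpha$ in $S$ does. Then $i$ and $\theta(i)$ would both lie in $S$, which we have excluded. By Lemmas~\ref{lem:anchor}(c) and~\ref{lem:move}, $(\alpha\theta)_{N\setminus S}$ is anchored in $V_3$ except with probability $O(\kappa/\lambda)$. So $p$ is good with high probability. By Markov's inequality, with high probability at least $n/2$ indices are good.

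Put $v=|V_3|$. We next show that with high probability, for all products $\tau,\tau'$ with different indices, $(\pi\tau)_{V_3}$ and $(\pi\tau')_{V_3}$ agree at only $O(v/\sqrt\lambda)$ points. At the price of a factor $n$ we may take $\pi$ uniform. Let $\theta=\tau^{-1}\tau'$, and let $U$ be the union of its support and $V_3$. Then $\frac12\sqrt{n\lambda}\le|U|\le\sqrt n\lambda$. The permutation $\alpha=(\pi\tau)_U$ is uniform, and we must compare $\alpha_{V_3}$ with $(\alpha\theta)_{V_3}$.

Follow $\alpha$ and $\alpha\theta$ from $i\in V_3$, revealing values of $\alpha$ as they are needed. Both first go to $\alpha(i)$, which is moved by $\theta$ except with probability $O(1/\sqrt\lambda)$. They then call for values of $\alpha$ at different arguments. Except with probability $O(n^{-1/4})$, both reach $V_3$ within $n^{1/8}$ steps and no further argument is called twice. In that case they reach $V_3$ at different points. So the mean number of agreements is $O(v/\sqrt\lambda)$. Exchanging two values of $\alpha$ changes this number by at most 4. By Azuma's inequality it exceeds its mean by $v/\sqrt\lambda$ with probability at most $\exp(-c\sqrt n/\lambda^2)$. There are at most $n^2$ products, so the claim follows.

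Finally, let $\sigma$ be an independent uniform permutation of $V_3$. Then $\sigma\pi$ has the same law as $\pi$. Condition on a $\pi$ with the two properties just proved, and on the sign of $\sigma$. For each good $p$ choose a product $\tau$ such that $\pi\tau$ is anchored in $V_3$ and $\gamma_p=\sigma(\pi\tau)_{V_3}$ has the sign of a $v$-cycle. This is possible because an anchored permutation has as many cycles as the permutation it induces. If $\gamma_p$ is a $v$-cycle then $\sigma\pi\tau$ is a single cycle, and this has probability $2/v$.

Given that it is a $v$-cycle, $\gamma_p$ is a uniform one. For $p'\ne p$ we have $\gamma_{p'}=\gamma_p\theta$, where $\theta$ is fixed and moves $(1-o(1))v$ points. Inducing on these points and using (\ref{eq:boc}), we find that $\gamma_{p'}$ is also a $v$-cycle with conditional probability at most $(2+o(1))/v$. So the number of successful $p$ has mean $\mu\ge n/v\to\infty$ and variance $o(\mu^2)$. It is positive with high probability.
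\epf

\section{Computing the minimum tour}\label{sec:alg}

\subsection{The algorithm}

We regard a cycle of an assignment both as a set of entries and as a set of rows. An assignment {\em breaks\/} a cycle if it omits one of its entries. A tour breaks every cycle of length less than $n$.

An ordered list of such cycles defines a search tree, in the manner of Eastman \cite{ea}. Each node carries a set $F$ of deleted entries, the assignment $M_F$, and the value $\val(M_F)$. The root has $F=\emptyset$. If $M_F$ breaks all the listed cycles, the node is a {\em leaf}. Otherwise we take the first listed cycle contained in $M_F$, and form a child $F\cup\{e\}$ for each of its entries $e$. Nodes of infinite value are discarded. Every assignment that breaks all the listed cycles avoids $F$ for some leaf.

The {\em extended tree\/} has, below each leaf, a chain consisting of the other assignments of $X^F$ in increasing order of value. Murty's method \cite{mu} produces each successive member by solving at most $n$ assignment problems. Values never decrease as we descend. So we can visit the nodes of either tree in order of value, solving at most $n$ assignment problems for each node visited.

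The algorithm is as follows.
\begin{enumerate}
\item Find $M_0$, and list its cycles that miss $V_1$ in increasing order of length. Let $S_1$ be the set of their rows.
\item Search the tree of this list up to its first leaf, obtaining the least assignment $M_1$ that breaks these cycles. Append to the list the cycles of $M_1$ that miss $V_2\cup S_1$.
\item Search the extended tree of the enlarged list, and return the first tour found.
\end{enumerate}
Every tour occurs in the extended tree, so the answer is always correct. For small $n$ any exact method will do.

We denote the enlarged list by $C_1,\dots,C_k$, the set of its rows by $S$, and $S\setminus S_1$ by $S_2$. Let $v_i$ be the least value of an assignment that breaks $C_1,\dots,C_i$, so that $v_0=\min(X)$. Let $M_2$ attain $v_k$. We will show that $\tour(X)$ exceeds $v_k$ by only $O((\lambda/n)^{3/2})$.

\subsection{The law of the listed cycles}\label{sec:law}

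We may suppose that the input is $X$ with its columns renamed by an independent uniform permutation $\phi$. An assignment $M$ of $X$ then has the cycles of $\phi M$, and $\phi M_0$ is uniform and independent of $X$.

Condition on $X$ and on the cycles of $\phi M_0$ that miss $V_1$. This determines $M_1$ and the restriction of $\phi^{-1}$ to $S_1$, and the rest of $\phi M_0$ is $V_1$-uniform. The number of these cycles is a sum of independent indicators with total mean at most $\lambda/2$, so it is at most $\lambda$ with high probability. By Lemma~\ref{lem:all}(b), $M_1$ is then within distance $\sqrt n\lambda^{2.1}=o(|V_1|)$ of $M_0$. By Lemma~\ref{lem:move}, the conditional law of $\pi_1=(\phi M_1)_{[n]\setminus S_1}$ is within $o(1)$ of $V_1$-uniform.

{\em From now on we take $\pi_1$ to be exactly $V_1$-uniform.} Since $\pi_1$ determines the rest of $\phi$, this changes the law of $(X,\phi)$ by $o(1)$ in total variation. The cycles in $S_1$, together with $\pi_1$, now form a uniform permutation $\pi^*$ of $[n]$ that is independent of $X$.

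A cycle of $\pi_1$ is a cycle of $\phi M_1$ unless it contains one of the at most $|S_1|$ rows that $\phi M_1$ sends into $S_1$. By Lemma~\ref{lem:anchor}(b), the probability that this happens to some cycle missing $V_2$ is at most $n/(|V_1||V_2|)=o(1)$. We may therefore define the appended cycles to be the entries of $M_1$ in the rows of the cycles of $\pi_1$ that miss $V_2$. This agrees with the algorithm with high probability. As sets of rows, {\em the listed cycles are now exactly the cycles of $\pi^*$ that miss $V_2$.}

Let $2^{a^*}$ be the largest power of 2 not exceeding $\sqrt n/\lambda^4$. The {\em class\/} of a cycle of length $\ell$ is $\min(\lfloor\log_2\ell\rfloor,a^*)$. Write $a(i)$ for the class of $C_i$. With high probability:
\begin{itemize}
\item[(L1)] $k\le\lambda$ and $|S|\le\sqrt n$;
\item[(L2)] at most $\kappa$ listed cycles have class $a^*$, and at most $\kappa$ meet $V_0$;
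\item[(L3)] the appended cycles have class $a^*$, so that $a(1)\le\dots\le a(k)$.
\end{itemize}
Indeed, $k$ is bounded as above, and $E|S|\le n/|V_2|$. The expected number of cycles of $\pi^*$ with length between $2^{a^*}$ and $\sqrt n$ is $O(\log\lambda)$, and so is the expected number that meet $V_0$ but not $V_2$. Finally, the expected number of cycles of length at most $2^{a^*}$ that meet $V_1$ is at most $2^{a^*}|V_1|/n\le1/\lambda$.

\begin{lemma}\label{lem:slack}
Put $Y_i=n2^{a(i)}(v_i-v_{i-1})$. With high probability $\sum_iY_i\le C\lambda$. Moreover $n(v_k-v_0)$ converges in law to $W$.
\end{lemma}
\pf
The rows of $X$ are exchangeable. So, given $X$, the lengths $\ell_i$ and the step at which each cycle was listed, we may regard the row sets of the $C_i$ as uniformly random disjoint sets. Assume (L1) and the conclusions of Lemma~\ref{lem:all}, and condition also on $C_1,\dots,C_{i-1}$.

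We have $v_{i-1}=\val(M_F)$, where $F$ has one entry from each earlier cycle. If $r$ is a row of $C_i$, then $v_i-v_{i-1}\le\delta_r(X^F)$. For either $M_F$ already breaks $C_i$, or we may delete its entry in row $r$. Apply Lemma~\ref{lem:all}(c) with $s=tn/2^{a(i)}$. The rows of $C_i$ miss the $s$ rows of small penalty with probability at most $(1-s/(2n))^{\ell_i}$. Hence, conditionally,
$$\Pr(Y_i>Ct)\le e^{-t/2}\qquad\text{for }1\le t\le c2^{a(i)}.$$
Let $Y_i'$ be $Y_i$ truncated at the top of this range, namely at $Cc2^{a(i)}$. Then $Y_i'$ has a conditional exponential tail, and $\sum Y_i'\le C\lambda$ with high probability.

Fix a large $L$. A uniform permutation has on average $1/\ell$ cycles of length $\ell$. It follows that
$$\Pr(Y_i\ne Y_i'\text{ for some }i\text{ with }\ell_i>L)\quad\text{and}\quad E\sum_{\ell_i>L}\frac{Y_i'}{2^{a(i)}}$$
are both at most $C/L+o(1)$.

With high probability all cycles of $\pi^*$ of length at most $L$ miss $V_1$, and so form an initial part $C_1,\dots,C_j$ of the list. The numbers of them of each length $\ell$ converge to independent Poisson variables of means $1/\ell$. By Proposition~\ref{pro:rows},
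$$n(v_j-v_0)-\sum_{i\le j}\ \min_{r\in C_i}n\delta_r(X)\to0$$
in probability, and the minima behave as independent variables that exceed $t$ with probability $G(t)^{\ell_i}$. So $n(v_j-v_0)$ converges in law to the part of $W$ coming from the terms $\ell\le L$. In particular $\sum_{i\le j}Y_i\le Ln(v_j-v_0)\le\lambda$ with high probability. Both assertions follow on letting $L\to\infty$, since the constant $C$ does not depend on $L$.
\epf

Let $\cal R$ denote the data consisting of $X$ and the restriction of $\phi^{-1}$ to $S$. These data determine the list and $M_2$.

\begin{lemma}\label{lem:base}
With high probability $\phi M_2$ has no cycle contained in $S$, and the conditional law of $(\phi M_2)_{[n]\setminus S}$ given $\cal R$ is within $o(1)$ of $V_2$-uniform.
\end{lemma}
\pf
Let $\Gamma$ be the set of entries that belong to some assignment of value at most $\min(X)+\lambda^2/n$. Given the other entries, an entry lies in $\Gamma\setminus M_0$ only if it falls in a certain interval of length $\lambda^2/n$. So $E|\Gamma|\le n+n\lambda^2$. By Lemma~\ref{lem:slack}, $M_2\subseteq\Gamma$ with high probability.

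Since $M_2$ breaks the listed cycles, a cycle of $\phi M_2$ inside $S$ must use an unlisted entry with row in $S$ and column in $M_0(S_1)\cup M_1(S_2)$. Given $X$, this requires of a particular entry that two distinct rows lie in $S$. The second row is determined either by $X$, or by $X$ and the first part of the list. Applying Lemma~\ref{lem:anchor}(b) to $\pi^*$ in the first case, and to $\phi M_0$ and then $\pi_1$ in the second, we bound the probability by $C/|V_2|^2$. As $E|\Gamma|=o(|V_2|^2)$, the first assertion follows.

Given $\cal R$, the permutation $(\phi M_1)_{[n]\setminus S}$ is $V_2$-uniform. By Lemma~\ref{lem:move}, it remains to show that $M_1$ and $M_2$ are at distance $o(|V_2|)$ with high probability. We use a form of the winner gap argument of Beier and V\"ocking \cite{bv}.

Put $\epsilon=\lambda^6n^{-3/2}$. By (L3) and Lemma~\ref{lem:slack}, $\val(M_2)\le\val(M_1)+\epsilon$ with high probability. Call an entry $e$ {\em doubtful\/} if it lies in a cycle of $\phi M_0$ that misses $V_0$ and if, among the assignments that break the cycles of step 1, the least containing $e$ and the least omitting $e$ differ in value by at most $\epsilon$.

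Let $M^e$ be the least assignment containing $e$. It depends on neither $x_e$ nor $\phi$, and it equals $M_0$ when $e$ is doubtful. Condition on $\phi$ and on the entries other than $e$. For $e$ to be doubtful, its cycle in $\phi M^e$ must miss $V_0$, and $x_e$ must lie in an interval of length $2\epsilon$ determined by the conditioning. So the expected number of doubtful entries is at most $2n^2\epsilon/|V_0|=O(1/\lambda)$.

With high probability, then, $M_1$ and $M_2$ omit the same entries from the listed cycles that miss $V_0$. Let $F_0$ contain one omitted entry from each of these cycles. By (L2), $M_1=M_{F_0\cup F_1}$ and $M_2=M_{F_0\cup F_2}$ with $|F_1|,|F_2|\le\kappa$. By Lemma~\ref{lem:all}(b) their distance is at most $2\kappa\sqrt n\lambda^{1.1}=o(|V_2|)$.
\epf

\subsection{The counting lemma}

Call a node of the (unextended) tree of the enlarged list {\em live\/} if its value is at most $v_k+\lambda^2n^{-3/2}$. The next lemma says that there are few live nodes, and that their matrices behave, up to a polynomial factor, as though the deleted entries had been chosen in advance.

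\begin{lemma}\label{lem:count}
There are a constant $C_0$ and an event $\cal G$ of high probability such that, for every nonnegative function $\Psi$,
$$E\Big(1_{\cal G}\sum_{\text{\rm live nodes }F}\Psi(X^F,S)\Big)\le n^{C_0}\max_{F',S'}E\big(\Psi(X^{F'},S')\big).$$
The maximum is over fixed sets $F'$ of at most $\lambda$ positions and $S'$ of at most $\sqrt n$ rows.
\end{lemma}
\pf
Let $\cal G$ be the event that (L1)--(L3) hold and $\sum Y_i\le C\lambda$. A node is reached by deleting entries $e_1,\dots,e_j$ in turn. They lie in different listed cycles, so $j\le\lambda$ on $\cal G$. Put $F_t=\{e_1,\dots,e_t\}$ and
$$\eta_t=\val(M_{F_t})-\val(M_{F_{t-1}})>0.$$
Let $a_t$ now denote the class of the cycle containing $e_t$, and put $A_t=\max(a_1,\dots,a_t)$.

Consider the first $t$ with $A_t=a$. The assignment $M_{F_{t-1}}$ breaks all the listed cycles of class less than $a$, because we branch on the first unbroken cycle. So, for a live node,
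$$\sum_{t:A_t=a}\eta_t\le\lambda^2n^{-3/2}+\sum_{i:a(i)\ge a}(v_i-v_{i-1}).$$
Multiplying by $n2^a$ and summing over $a\le a^*$, we find that on $\cal G$
\begin{equation}\label{eq:weight}
\sum_tn2^{A_t}\eta_t\le1+2\sum_iY_i\le C\lambda.
\end{equation}

Now fix positions $e_1,\dots,e_j$ in distinct rows and classes $a_1,\dots,a_j$, at most $\kappa$ of which equal $a^*$. Each $\eta_t$ is the positive part of $h_t-x_{e_t}$, where $h_t$ depends only on the entries outside $F_t$. Integrating over $x_{e_1},x_{e_2},\dots,x_{e_j}$ in this order gives
\begin{equation}\label{eq:integrate}
E\Big(\prod_t1_{\{\eta_t>0\}}\exp(-n2^{A_t}\eta_t)\ \Big|\ X^{F_j}\Big)\le\prod_t\frac1{n2^{A_t}}.
\end{equation}

The permutation $\pi^*$ is independent of $X$ and determines $S$. The rows of the $e_t$ lie in distinct cycles of $\pi^*$ of prescribed lengths with probability at most $(n-j)!/n!$. A class $a<a^*$ allows $2^a$ lengths, and on $\cal G$ the class $a^*$ allows at most $\sqrt n\le2\lambda^42^{a^*}$. There are $n^jn!/(n-j)!$ sequences of positions. Combining these facts with (\ref{eq:weight}) and (\ref{eq:integrate}), we bound the left side of the lemma by the maximum on the right times
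$$n^C(2\lambda^4)^\kappa\sum_{j\le\lambda}\ \sum_{a_1,\dots,a_j}\ \prod_t2^{a_t-A_t}.$$
There are at most $2^{j+a^*}$ weakly increasing sequences $(A_t)$, and each contributes at most $2^j$ to the inner sum. Since $a^*\le\lambda$ and $(2\lambda^4)^\kappa=n^{o(1)}$, the whole expression is at most $n^{C_0}$.
\epf

\subsection{Proofs of the main theorems}

We first show that, for some constant $A'$, with high probability
\begin{equation}\label{eq:final}
v_k\le\tour(X)\le v_k+A'(\lambda/n)^{3/2}.
\end{equation}
The first inequality always holds. For the second, take $A=C_0+6$ in Proposition~\ref{pro:kit}. Let $\Psi(X^F,S)$ indicate that $X^F$ has minimum at most 3 but has no kit as in that proposition fixing $S\cup V_3$. By Section~\ref{sec:delete}, $\Psi$ has mean at most $n^{-C_0-1}$ for fixed $F$ and $S$. By Lemmas~\ref{lem:count} and~\ref{lem:all}(a), with high probability every live node has such a kit. One of the live leaves carries $M_2$. Choose a kit for it as a function of $\cal R$.

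By Lemma~\ref{lem:base} we can apply Lemma~\ref{lem:close} to $\pi=(\phi M_2)_{[n]\setminus S}$. With high probability there is a product $\tau$ for which
$$(\phi M_2\tau)_{[n]\setminus S}=\pi\tau$$
is a single cycle. Since $\tau$ fixes $S$ pointwise and $\phi M_2$ has no cycle inside $S$, neither has $\phi M_2\tau$. So $M_2\tau$ is a tour, and (\ref{eq:final}) follows.

\medskip
\noindent{\em Proof of Theorem~\ref{th:gap}:\/}\ By (\ref{eq:final}), $n(\tour(X)-v_k)$ tends to 0 in probability. Now apply Lemma~\ref{lem:slack}.
\epf

\noindent{\em Proof of Theorem~\ref{th:alg}:\/}\ The tree searched in step 2 is an upper part of the tree of the enlarged list. In both searches we visit only nodes of value at most $\tour(X)$. Every leaf of the enlarged tree has value at least $v_k$. So when (\ref{eq:final}) holds, each visited node is either live, or lies in the chain below a live leaf $F$ and has value at most $\val(M_F)+A'(\lambda/n)^{3/2}$.

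Let $\Psi(X^F)$ be the number of assignments of $X^F$ within $A'(\lambda/n)^{3/2}$ of its minimum if that minimum is at most 3, and 0 otherwise. With high probability each search visits at most $\sum\Psi(X^F)$ nodes, the sum being over the live nodes. By Proposition~\ref{pro:count}(b), Section~\ref{sec:delete}, Lemma~\ref{lem:count} and Markov's inequality, this sum is at most $n^{C_0+A'+C}$ with high probability. Each visit takes polynomial time.
\epf

\section{Other distributions}\label{sec:other}

\begin{theorem}
Theorems~\ref{th:alg} and~\ref{th:gap} hold for independent entries from any fixed distribution on $[0,\infty)$ that has density $1+O(x)$ in a neighborhood of 0. In particular they hold for entries uniform on $[0,1]$.
\end{theorem}
\pf
Put $\eta=n^{-3/4}$. The laws of $\min(x,\eta)$ under the given and the exponential distribution are at squared Hellinger distance $O(\eta^3)=o(n^{-2})$. So we can couple the two matrices in such a way that, with high probability, they differ only at positions where both entries are at least $\eta$.

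Take $u,w$ from the exponential matrix. By (\ref{eq:range}), with high probability every $u_i-w_j$ is at most $\eta/2$. In both matrices the numbers $x_{ij}-u_i+w_j$ are then nonnegative, and they are at least $\eta/2$ wherever the matrices differ. So the two matrices have the same minimum, and the same assignments, with the same values, within less than $\eta/2$ of it. By Theorem~\ref{th:gap} these include the minimum tour with high probability. The algorithm then visits the same nodes for both.
\epf

We have made no attempt to keep the exponent in Theorem~\ref{th:alg} small. We have not proved that the expected running time is polynomial, nor that the means converge in Theorem~\ref{th:gap}. With Parisi's formula for exponential entries, the latter would give $E(\tour(X))=\zeta(2)+(E(W)-1)/n+o(1/n)$.

\end{document}
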